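\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\lt}{lt}
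\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Cayley identities, gradient inequalities,\\
and the degree of the Bernstein--Sato polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the degree of the Bernstein--Sato polynomial of any holomorphic
germ in $n$ variables lies between $L$ and $1+(L-1)^n$, where $1-1/L$ is the
exponent in \L ojasiewicz's gradient inequality. In particular, the degree is at
least the multiplicity. This settles a conjecture of Caracciolo, Sokal and
Sportiello, and shows that every identity of Cayley type computes the
Bernstein--Sato polynomial exactly. We also prove a converse: among homaloidal
polynomials, the existence of a Cayley identity can be read off from the two
leading terms of the Bernstein--Sato polynomial.
\end{abstract}

\noindent
{\bf Key Words:} Cayley identity, Bernstein--Sato polynomial, $b$-function,
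Weyl algebra, \L ojasiewicz exponent, multiplicity, monodromy, homaloidal
polynomial, effective Nullstellensatz.

\section{Introduction}

Let $X=(x_{ij})$ be a $k\times k$ matrix of commuting indeterminates, and let
$\partial=(\partial/\partial x_{ij})$. The Capelli identity implies the
{\em Cayley identity}
\begin{equation}\label{eq.cayley}
 \det(\partial)\,(\det X)^{s+1}\;=\;(s+1)(s+2)\cdots(s+k)\,(\det X)^s
\end{equation}
(see \cite[Appendix]{CSS1}). Let us say that a homogeneous polynomial $f$ of
degree $d\ge1$ {\em satisfies a Cayley identity} if
\begin{equation}\label{eq.cayleygen}
 Q(\partial)\,f^{s+1}\;=\;\beta(s)\,f^s
\end{equation}
for a constant-coefficient operator $Q(\partial)$ and a nonzero polynomial
$\beta$. Only the part of $Q$ of degree $d$ contributes, so we take $Q$
homogeneous of degree $d$, and $\deg\beta\le d$.

Such polynomials are rare. If we allow variable coefficients, however, then
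every polynomial, and indeed every nonzero holomorphic germ $f$ at
$0\in\C^n$, satisfies an equation
\begin{equation}\label{eq.BS}
 P(s,x,\partial)\,f^{s+1}\;=\;b(s)\,f^s
\end{equation}
with $b\ne0$ \cite{Bernstein,Bjork}. The monic $b$ of least degree is the
{\em Bernstein--Sato polynomial} $b_f(s)=\prod_j(s+\alpha_j)$. The numbers
$\alpha_j$ are positive and rational \cite{Kashiwara76}. For homogeneous $f$,
the polynomial and its germ at $0$ have the same $b_f$.

Caracciolo, Sokal and Sportiello \cite{CSS2} proved a long list of identities
of the form \eqref{eq.cayleygen}, and asked whether their polynomials $\beta$
are minimal. They conjectured, much more generally, that
\begin{equation}\label{eq.conj}
 \deg b_f\;\ge\;\deg f\qquad\hbox{for every homogeneous polynomial $f$}
\end{equation}
\cite[Conjecture~9.1]{CSS2}. The difficulty is that the order of $P$ may have
to exceed $\deg b_f$ (Example~\ref{ex.quintic}). The principal symbol of $P$
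then carries no information about $b_f$.

Our aim is to determine what the degree of $b_f$ measures, for arbitrary
singularities. The answer involves one metric and one topological invariant.

\begin{definition}
Let $f$ be a nonzero holomorphic germ at $0\in\C^n$ with $f(0)=0$.
\begin{itemize}
\item[(a)] Let $\theta(f)$ be the infimum of the $\theta\ge0$ such that
$|f|^\theta\le C\,|\nabla f|$ near $0$ for some constant $C$.
\L ojasiewicz \cite{Loj} showed that $\theta(f)<1$. We put
$L(f):=1/(1-\theta(f))$.
\item[(b)] Let $N(f)$ be the degree of the minimal polynomial of the monodromy
$T$ on the germ at $0$ of the perverse sheaf of nearby cycles of $f$.
\end{itemize}
\end{definition}

\noindent
We write $\mult f$ for the order of vanishing of $f$ at $0$. Our main theorem
reads as follows.

\begin{theorem}[degree of the Bernstein--Sato polynomial]\label{thm.main}
Let $f$ be a nonzero holomorphic germ at $0\in\C^n$ with $f(0)=0$. Then
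\begin{itemize}
\item[(a)] $\ \mult f\;\le\;L(f)\;\le\;N(f)\;\le\;\deg b_f\,$;
\item[(b)] $\ \deg b_f\;\le\;1+(L(f)-1)^n$.
\end{itemize}
Moreover $|f|^{1-1/N}\le C\,|\nabla f|$ near $0$, for $N=N(f)$ and hence for
$N=\deg b_f$.
\end{theorem}

The singularity need not be isolated, and $f$ need not be reduced. Part (a) is
a chain of equalities for the determinant. Part (b) is asymptotically sharp for
each $n$, including its leading constant (Example~\ref{ex.brieskorn}). For
homogeneous polynomials we obtain \eqref{eq.conj}, together with an upper
bound:

\begin{corollary}[minimality of Cayley identities]\label{cor.homog}
Let $f$ be a homogeneous polynomial of degree $d\ge1$ in $n$ variables.
\begin{itemize}
\item[(a)] We have $\ d\le\deg b_f\le 1+(d-1)^n$.
\item[(b)] If \eqref{eq.cayleygen} holds, then $\beta$ is a constant multiple
of $b_f$, and $L(f)=d$. The minimal polynomial of the monodromy is
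$\prod_{j=1}^d(T-e^{2\pi i\alpha_j})$. In particular, this product has integer
coefficients.
\end{itemize}
\end{corollary}

\noindent
Since $b_f$ is unchanged by extension of the ground field, part (a) and the
minimality of $\beta$ hold over every field of characteristic zero.

Cayley identities are thus cases of equality in a universal inequality. We next
ask whether the Bernstein--Sato polynomial detects them. Call a homogeneous
polynomial $f$ {\em nondegenerate} if the rational map
$\nabla\log f\colon\C^n\dashrightarrow\C^n$ is dominant, and {\em homaloidal}
if this map is birational. In the latter case, the {\em multiplicative Legendre
transform} \cite{EKP} of $f$ is the rational function $g$ defined by
$g(\nabla\log f)=1/f$. It is homogeneous of the same degree as $f$.

\begin{theorem}[converse of the Cayley identity]\label{thm.converse}
Let $f$ be a nondegenerate homogeneous polynomial of degree $d$ in $n$
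variables.
\begin{itemize}
\item[(a)] $f$ satisfies a Cayley identity if and only if $f$ is homaloidal and
\begin{equation}\label{eq.twoterms}
 b_f(s)\;=\;s^d+\frac{n+d}{2}\,s^{d-1}+\hbox{terms of lower degree}.
\end{equation}
\item[(b)] Suppose that $f$ is homaloidal and $\deg b_f=d$. Then $g$ is a
polynomial, and
\[
 \kappa\;:=\;\frac{n+d}{2}-\sum_{j=1}^d\alpha_j
\]
is a nonnegative integer. If $\kappa=0$, then $g(\partial)f^{s+1}=b_f(s)f^s$.
\end{itemize}
\end{theorem}

Theorem~\ref{thm.main} also has consequences unrelated to determinants. It
says that the Bernstein--Sato polynomial bounds the complexity of a
singularity.

\begin{corollary}[boundedness]\label{cor.bounded}
For a set of germs as in Theorem~\ref{thm.main}, with $n$ fixed, the following
are equivalent:
\begin{itemize}
\item[(a)] the exponents $\theta(f)$ are bounded away from $1$;
\item[(b)] the roots of the polynomials $b_f$ have a common denominator;
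\item[(c)] there are only finitely many distinct polynomials $b_f$.
\end{itemize}
\end{corollary}

\begin{corollary}[determinacy and Nullstellensatz]\label{cor.null}
\leavevmode
\begin{itemize}
\item[(a)] Let $f$ have an isolated singularity at $0$, and let $N=N(f)$ or
$N=\deg b_f$. Then $|\nabla f|\ge c\,|x|^{N-1}$ near $0$, with $c>0$. The Milnor
number is at most $(N-1)^n$, and $f$ is topologically equivalent to its Taylor
polynomial of degree $N$.
\item[(b)] Let $\fa=(F_1,\ldots,F_r)$ be a nonzero proper ideal of
$\C[x_1,\ldots,x_n]$, and let $N$ be the degree of its Bernstein--Sato
polynomial in the sense of \cite{BMS}. Then locally
$\dist(x,V(\fa))^N\le C\,|F(x)|$. Hence $(\sqrt{\fa})^N$ lies in the integral
closure of $\fa$, and $(\sqrt{\fa})^{nN}\subseteq\fa$.
\end{itemize}
\end{corollary}

Several special cases of these results are known. Brian\c con and Maisonobe
\cite{BM} showed that $b_f=s+1$ only for smooth germs; this is the first case
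of Theorem~\ref{thm.main}(a). By A'Campo's formula \cite{ACampo}, the Lefschetz
number of $T^k$ vanishes for $0<k<\mult f$. With a Vandermonde determinant,
this gives $\deg b_f\ge\mult f$ whenever the monodromy zeta function is
nontrivial. That argument says nothing about $\det X$, whose Milnor fibre is
$SL_k$. For isolated singularities, Theorem~\ref{thm.main}(b) follows from
Malgrange's bound $\deg b_f\le\mu+1$ \cite{Malgrange75} and Teissier's work on
polar curves \cite{Teissier}.

For relative invariants of reductive prehomogeneous vector spaces, the
minimality of $\beta$ and its cyclotomic property are known
\cite{Gyoja,DG}. Not all Cayley identities arise from such spaces, as the
quartics of Kogiso and Sato \cite{KS} show. Our arguments use no group.
Finally, the multiplicities of individual roots have been studied by Saito
\cite{Saito94} and recently by L\H orincz and Yang \cite{LY}. To our knowledge,
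neither \eqref{eq.conj} nor a general comparison of $\deg b_f$ with $L(f)$ has
been proved before.

The paper is arranged as follows. Section~\ref{sec.leading} establishes a
finiteness property of the leading terms, in $s$, of the expressions $Pf^s$.
Sections~\ref{sec.lower} and~\ref{sec.upper} deduce the two halves of
Theorem~\ref{thm.main}. Section~\ref{sec.cayley} treats Cayley identities, and
Section~\ref{sec.apps} proves Corollaries~\ref{cor.bounded}
and~\ref{cor.null}. Section~\ref{sec.further} lists what remains open. The
Appendix gives a second, arithmetic proof of \eqref{eq.conj}.

\section{Properties of leading terms}\label{sec.leading}

Let $\cO=\C\{x_1,\ldots,x_n\}$, with maximal ideal $\fm$, and let $\cD$ be the
ring of differential operators with coefficients in $\cO$. Fix
$0\ne f\in\fm$, and put $f_i=\partial_if$ and $\fj=(f,f_1,\ldots,f_n)$. We work
with the $\cD[s]$-modules
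\[
 R\;:=\;\cD[s]\,f^s\;\subseteq\;\cE\;:=\;\cO[1/f,s]\,f^s .
\]
The shift $t\bigl(a(x,s)f^s\bigr):=a(x,s+1)f^{s+1}$ is a $\cD$-linear bijection
of $\cE$, and $ts=(s+1)t$. Equation \eqref{eq.BS} says that
$b(s)R\subseteq tR$.

If $m=(a_ps^p+\cdots+a_0)f^s$ with $a_p\ne0$, we call $p$ the {\em $s$-degree}
of $m$, and $\lt(m):=a_ps^p$ its {\em leading term}. Filter $\cE$ by
$s$-degree. The associated graded module is $\cO[1/f][s]$, and on it the
operators $s$, $\partial_i$ and $t$ act as multiplication by
\begin{equation}\label{eq.rules}
 s,\qquad \xi_i:=sf_i/f,\qquad f
\end{equation}
respectively. Let
\[
 A\;:=\;\cO[s,\xi_1,\ldots,\xi_n]\;=\;\bigoplus_{p\ge0}\fj^p\,(s/f)^p .
\]
This is the Rees algebra of $\fj$. It is a graded domain of dimension $n+1$,
finitely generated over the excellent local ring $\cO$. Hence its normalization
$\overline A$ is a finite $A$-module, height-one primes of $\overline A$
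contract to height-one primes of $A$, and $\dim A/\fp=n$ for each homogeneous
prime $\fp$ of height one.

The module $R$ carries two filtrations:
\begin{itemize}
\item $F_p$ consists of the elements of $R$ of $s$-degree at most $p$;
\item $G_q$ consists of the elements $Pf^s$ where $P$ has {\em total order} at
most $q$, each of $s,\partial_1,\ldots,\partial_n$ having order $1$.
\end{itemize}
We have $G_p\subseteq F_p$. The inclusion can be strict, because the top powers
of $s$ in $Pf^s$ can cancel. Put
\[
 M\;:=\;\gr^FR,\qquad B\;:=\;\gr^GR .
\]
Both are modules over the polynomial ring
$S:=\gr\cD[s]=\cO[\partial_1,\ldots,\partial_n,s]$. The module $B$ is cyclic.
The module $M$ is spanned by the leading terms of elements of $R$, and
$A\subseteq M\subseteq A[1/f]$.

We need one substantial result from the literature.

\begin{theorem}[Kashiwara {\cite[Theorems~5.3 and~6.3]{Kashiwara76}}]
\label{thm.kashiwara}
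\leavevmode
\begin{itemize}
\item[(a)] $R$ is finitely generated over $\cD$. Its characteristic variety $W$
is the closure of $\{(x,\lambda\nabla f(x))\colon f(x)\ne0,\ \lambda\in\C\}$.
\item[(b)] $f^s$ is annihilated by an operator $s^r+P_1s^{r-1}+\cdots+P_r$,
where $P_i\in\cD$ has order at most $i$.
\end{itemize}
\end{theorem}

By (b), $B$ is finite over $\gr\cD$. So $G$ is a good filtration over $\cD$,
and the support of $B$ over $\gr\cD$ is $W$. This variety is irreducible of
dimension $n+1$, and $f$ does not vanish identically on it. Therefore
\begin{equation}\label{eq.dimB}
 \dim B/fB\;\le\;n .
\end{equation}

To compare the two filtrations, define for $k\ge0$ the $S$-submodules
\[
 M^k:=\bigoplus_p\frac{F_p\cap G_{p+k}+F_{p-1}}{F_{p-1}}\subseteq M,
 \qquad
 B^k:=\bigoplus_q\frac{F_{q-k}\cap G_q+G_{q-1}}{G_{q-1}}\subseteq B .
\]
The $M^k$ increase from $M^0=A$, and their union is $M$. The $B^k$ decrease
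from $B^0=B$, and $B^1$ is the kernel of the natural surjection $B\to A$.

\begin{lemma}[Exchange Lemma]\label{lem.exchange}
For $k\ge1$ we have $M^k/M^{k-1}\cong B^k/B^{k+1}$ as $S$-modules.
\end{lemma}

\begin{proof}
By the modular law, both sides are naturally isomorphic to
\[
 \bigoplus_p\frac{F_p\cap G_{p+k}}{F_{p-1}\cap G_{p+k}+F_p\cap G_{p+k-1}}\;.
 \qedhere
\]
\end{proof}

\begin{proposition}[finiteness of leading terms]\label{prop.finite}
$M$ is a finitely generated $A$-module.
\end{proposition}

\begin{proof}
The operators $f\partial_i-sf_i$ annihilate $f^s$. Hence $B[1/f]$ is a quotient
of $\cO[1/f][s]=A[1/f]$, and $B\to A$ becomes an isomorphism when $f$ is
inverted. So a power of $f$ kills $B^1$, and $\dim B^1\le n$ by
\eqref{eq.dimB}.

Let $\fp$ be one of the finitely many minimal primes of $fA$, regarded also as
a prime of $S$. Since $\dim A/\fp=n$, the localization $B^1_\fp$ has finite
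length. By the Exchange Lemma, $M_\fp/A_\fp$ has finite length too. So there is
an integer $c$ such that $f^cM\subseteq A_\fp$ for all these $\fp$.

Now let $\fq$ be a height-one prime of $\overline A$. If $f\in\fq$, then $\fq$
lies over one of the primes $\fp$. If $f\notin\fq$, then
$A[1/f]\subseteq\overline A_\fq$. In both cases $f^cM\subseteq\overline A_\fq$.
Intersecting over $\fq$ gives $M\subseteq f^{-c}\overline A$, which is a finite
$A$-module.
\end{proof}

\medskip\noindent
{\bf Historical remarks.} Up to a shift, $F$ is induced by the Hodge filtration
on the module associated with the graph of $f$. Proposition~\ref{prop.finite}
can therefore also be obtained from Saito's theory \cite{Saito88}. It is close
as well to the results of Gabber and Bj\"ork on good filtrations of pure
modules \cite[Appendix~IV]{Bjork}. We have given a direct proof in order to
show how little is needed. What matters below is that this good filtration is
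preserved {\em exactly} by the shift $t$.

\section{Proof of the lower bound}\label{sec.lower}

We prove a statement that applies to $R$ and to every module commensurable with
it.

\begin{proposition}\label{prop.lower}
Let $V$ be a nonzero subspace of $t^{-k}R$ for some integer $k$. Suppose that
$\beta(s)V\subseteq tV$, where $\beta$ is monic of degree $N$. Then $N\ge1$,
and $|f|^{1-1/N}\le C\,|\nabla f|$ near $0$.
\end{proposition}

\begin{proof}
The operator $t^{-1}\beta(s)$ maps $V$ into itself. By \eqref{eq.rules}, it
multiplies leading terms by $z:=s^N/f$. Choosing $0\ne m\in V$, we obtain
\[
 z^j\,\lt(m)\;\in\;f^{-k}M\qquad\hbox{for all }j\ge0 .
\]
By Proposition~\ref{prop.finite}, the ring $A[z]$ lies in a finitely generated
$A$-module. So $z$ is integral over $A$.

Take the homogeneous part of an equation of integral dependence, and use
$z=f^{N-1}(s/f)^N$. We get
\[
 f^{(N-1)r}+\sum_{i=1}^r a_i\,f^{(N-1)(r-i)}\;=\;0,\qquad a_i\in\fj^{Ni}.
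\]
The case $N=0$ is impossible, since $1/f$ is not integral over $\cO$. The usual
bound for the roots of a monic polynomial now gives
$|f|^{1-1/N}\le C(|f|+|\nabla f|)$. Near $0$ we have
$C|f|\le\frac12|f|^{1-1/N}$, so this term can be absorbed on the left.
\end{proof}

Taking $V=R$ and $\beta=b_f$ already gives $L(f)\le\deg b_f$. To bring in the
monodromy, we use the $V$-filtration of Malgrange \cite{Malgrange83} and
Kashiwara \cite{Kashiwara83}. They construct a $\cD[s]$-submodule $V$ of $\cE$
with the following properties.
\begin{itemize}
\item We have $tV\subseteq V$ and $t^kR\subseteq V\subseteq t^{-k}R$ for some
$k$.
\item The minimal polynomial $\beta_V$ of $s$ on $V/tV$ has its roots in
$[-1,0)$. It divides the polynomial obtained from $b_f$ by translating each
root into $[-1,0)$ by an integer, and it has the same zeros as that polynomial.
\item Under the Riemann--Hilbert correspondence, $V/tV$ corresponds to the
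nearby cycles, and $e^{-2\pi is}$ to the monodromy.
\end{itemize}
In particular, $\deg\beta_V=N(f)$, and
\begin{equation}\label{eq.divides}
 \hbox{the minimal polynomial of $T$ divides }\prod_j(T-e^{2\pi i\alpha_j})
 \hbox{ and has the same zeros.}
\end{equation}
This minimal polynomial has integer coefficients, because the nearby cycles are
defined over $\Q$ and its zeros are roots of unity.

\begin{proof}[Proof of Theorem~\ref{thm.main}(a) and of the gradient inequality]
The inequality $N(f)\le\deg b_f$ follows from \eqref{eq.divides}.
Proposition~\ref{prop.lower}, applied to $V$ and $\beta_V$, gives the gradient
inequality with $N=N(f)$. Hence $L(f)\le N(f)$.

Finally, let $d=\mult f$. On a general line through $0$, the function $|f|$ is
comparable to $|x|^d$, while $|\nabla f|=O(|x|^{d-1})$. So
$\theta(f)\ge1-1/d$, that is, $L(f)\ge d$.
\end{proof}

\begin{example}
We have $\deg b_f=2$ if and only if $f=x_1^2+\cdots+x_k^2$ in suitable
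coordinates, for some $k\ge1$. One direction is the classical formula
$b_f=(s+1)(s+k/2)$. For the other, $f$ is singular, and the splitting lemma
gives $f=x_1^2+\cdots+x_k^2+f'(x_{k+1},\ldots,x_n)$ with $f'\in\fm^3$.
Restrict the inequality $|f|^{1/2}\le C|\nabla f|$ to $x_1=\cdots=x_k=0$. If
$f'\ne0$, we obtain $\mult f'\le L(f')\le2$, a contradiction.
\end{example}

\section{Proof of the upper bound}\label{sec.upper}

If $f$ is smooth, then $b_f=s+1$ and $L(f)=1$. So in this section we suppose
that $\mult f\ge2$, and hence $L(f)\ge2$.

Let $\sum_Z\ord_Z(\fj)\,[Z]$ be the cycle of the exceptional divisor of the
blow-up $\operatorname{Proj}A$ of $\fj$, and put
\[
 \nu(f)\;:=\;\sum_Z\ord_Z(\fj).
\]
We first bound $\deg b_f$ by $\nu(f)$, and then bound $\nu(f)$ by $L(f)$. The
characteristic cycles in the first step go back to Ginzburg \cite{Ginzburg}.

\begin{lemma}\label{lem.length}
$\deg b_f\le1+\nu(f)$.
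\end{lemma}

\begin{proof}
Let $U$ be a finitely generated $\cD[s]$-module that is killed by a nonzero
polynomial in $s$, and suppose that $\dim\gr U\le n$ for a good filtration.
Let $e(U)$ be the sum of the lengths of $\gr U$ at the $n$-dimensional primes
of $S$. This number does not depend on the good filtration, and it is additive
in exact sequences. Since $\gr U$ is finite over $\gr\cD$, Bernstein's
inequality shows that $e(U)\ge1$ when $U\ne0$.

Apply the linear factors of the minimal polynomial of $s$ to $U$, one at a
time. This produces a strictly decreasing chain of submodules. So that minimal
polynomial has degree at most $e(U)$.

Now put
\[
 R_0:=sR+\sum_i\cD[s]\,\partial_if^s,\qquad R_1:=\cD[s]\,\fj\,f^s .
\]
Setting $s=0$ gives $R/R_0\cong\cO$, so $e(R/R_0)=1$. From
$\partial_if^{s+1}=(s+1)f_if^s$ we obtain
\begin{equation}\label{eq.R01}
 (s+1)R_1\;=\;tR_0\;\subseteq\;tR .
\end{equation}
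Therefore $b_f$ divides $s+1$ times the minimal polynomial of $s$ on $R/R_1$.
It remains to show that $e(R/R_1)=\nu(f)$.

The filtration $F$ is good by Proposition~\ref{prop.finite}. By
\eqref{eq.rules}, it gives
\[
 \gr(R/tR)=M/fM,\qquad \gr\bigl(R/(s+1)R\bigr)=M/sM .
\]
The $A$-module $M$ is finite and torsion-free of rank one. So, for $0\ne a\in A$
and a height-one prime $\fp$, the length of $M_\fp/aM_\fp$ equals the length
$\ord_\fp(a)$ of $A_\fp/aA_\fp$ \cite[Appendix~A]{Fulton}. Compute $e$ of the
quotient of $R$ by each side of the equality in \eqref{eq.R01}. This gives
\[
 \sum_\fp\ord_\fp(s)+e(R/R_1)\;=\;\sum_\fp\ord_\fp(f)+1 ,
\]
where $\fp$ runs over the homogeneous height-one primes of $A$.

At the irrelevant prime $A_+$ we have $\ord(s)=1$ and $\ord(f)=0$. Every other
$\fp$ is a prime divisor $Z$ of $\operatorname{Proj}A$. There some element
$as/f$ with $a\in\fj$ is a unit, and $a$ generates $\fj$ locally. Hence
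$\ord_\fp(f)-\ord_\fp(s)=\ord_Z(\fj)$. Summing over $\fp$ gives
$e(R/R_1)=\nu(f)$.
\end{proof}

Let $Y\subseteq\operatorname{Spec}\cO\times\PP^{n-1}\times\PP^n$ be the blow-up
of $\fm\fj$, embedded by $(x_1:\cdots:x_n)$ and $(f:f_1:\cdots:f_n)$. Let
$\widetilde Y$ be its normalization. The next lemma is a form of Teissier's
identity on polar curves \cite{Teissier}.

\begin{lemma}\label{lem.orders}
Let $Z$ be a prime divisor of $\widetilde Y$ lying over the origin. Then
\[
 \ord_Z(f)=\ord_Z(\fm)+\ord_Z(\fj),\qquad
 \ord_Z(\fj)\le(L(f)-1)\,\ord_Z(\fm).
\]
If $f$ is homogeneous of degree $d$, then $\ord_Z(\fj)=(d-1)\ord_Z(\fm)$.
\end{lemma}

\begin{proof}
Write $a,b,c$ for the orders of $\fm,\fj,f$ along $Z$. The gradient inequality
gives $b\le\theta(f)\,c<c$. In particular, $b$ is the least order of the $f_i$.

Near a general point of $Z$, choose analytic coordinates $(\epsilon,y)$ with
$Z=\{\epsilon=0\}$. Write
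\[
 x=\epsilon^a\ell,\qquad \nabla f=\epsilon^b\eta,\qquad f=\epsilon^cu ,
\]
where the vectors $\ell,\eta$ and the function $u$ do not vanish. Since $c>b$,
the map $([\ell],[\eta])\colon Z\to\PP^{n-1}\times\PP^{n-1}$ is finite. Its
image therefore has dimension $n-1$.

The identity $df=\sum_if_i\,dx_i$ reads
\[
 \epsilon^c\Bigl(cu\,\frac{d\epsilon}{\epsilon}+du\Bigr)
 \;=\;\epsilon^{a+b}\Bigl(a\,(\eta\cdot\ell)\,\frac{d\epsilon}{\epsilon}
 +\eta\cdot d\ell\Bigr).
\]
Hence $c\ge a+b$. Suppose that $c>a+b$. Then, on $Z$, the covector $\eta$
annihilates $\ell$ and all its $y$-derivatives. Let $r$ be the dimension of the
image of $[\ell]\colon Z\to\PP^{n-1}$. At a general point, $\eta$ annihilates
the tangent space to the cone over that image, which has dimension $r+1$. So the
image of $Z$ in $\PP^{n-1}\times\PP^{n-1}$ has dimension at most
$r+(n-r-2)=n-2$, a contradiction.

Thus $c=a+b$. The inequality $b\le\theta(f)(a+b)$ is then the second assertion.

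If $f$ is homogeneous, the image of $Z$ lies in the closure of the graph of the
projective gradient map. This closure is irreducible of dimension $n-1$, so $Z$
dominates the first factor. Then $\nabla f(\ell)\ne0$ at a general point of
$Z$, and $b=(d-1)a$.
\end{proof}

The last step is an inequality of B\'ezout type. The numbers $m_k$ and $e_k$ in
its proof are the polar multiplicities and Segre numbers of Gaffney and Gassler
\cite{GG}; the latter correspond to Massey's L\^e numbers \cite{Massey}.

\begin{lemma}\label{lem.bezout}
Suppose that $\rho\ge1$, and that $\ord_Z(\fj)\le\rho\,\ord_Z(\fm)$ for all
prime divisors $Z$ of $\widetilde Y$ over the origin. Then $\nu(f)\le\rho^n$.
\end{lemma}

\begin{proof}
Let $D$ and $E$ be the Cartier divisors on $Y$ defined by $\fm$ and $\fj$. Let
$h$ and $H$ be the hyperplane classes of $\PP^{n-1}$ and $\PP^n$. These are the
classes of $-D$ and $-E$ respectively.

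Write $[E]=E_0+E'$, where $E_0$ collects the components over the origin. Pushing
forward from $\widetilde Y$, the hypothesis gives $E_0\le\rho\,[D]$. The fibre
of $Y$ over the origin is projective, and monomials in $h$ and $H$ have
nonnegative degree on its effective cycles. Define the nonnegative integers
\begin{align*}
 m_k&:=\deg\bigl(h^{n-1-k}H^k\,[D]\bigr) && (0\le k\le n-1),\\
 e_k&:=\deg\bigl(h^{n-1-k}H^{k-1}\,D\cdot E'\bigr) && (1\le k\le n-1),
\end{align*}
together with $m_n:=0$ and $e_n:=\deg(H^{n-1}E_0)$. We have $m_0=1$, since
$\cO$ is regular.

Intersection of Cartier divisors is commutative
\cite[Theorem~2.4 and Section~20.1]{Fulton}. The equality
$E\cdot[D]=D\cdot[E]$ gives $H\,[D]+D\cdot E'=h\,E_0$. Therefore
\[
 m_k+e_k\;=\;\deg\bigl(h^{n-k}H^{k-1}E_0\bigr)\;\le\;\rho\,m_{k-1}
 \qquad(1\le k\le n),
\]
where the equality for $k=n$ holds by definition. Multiply by $\rho^{n-k}$ and
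sum over $k$. The $m_k$ telescope, leaving
\begin{equation}\label{eq.bezout}
 \sum_{k=1}^n\rho^{n-k}e_k\;\le\;\rho^n .
\end{equation}

It remains to see that $\nu(f)\le\sum_ke_k$. The map
$Y\to\operatorname{Proj}A$ is an isomorphism away from the origin, and it pushes
$[E]$ forward to the exceptional cycle. By the projection formula, the
components over the origin contribute at most $e_n$ to $\nu(f)$.

Each other component corresponds to a component $Z$ of $E'$ with the same
multiplicity. The cycle $D\cdot Z$ is effective and nonzero, since $Z$ meets the
closed fibre. As $h+H$ is ample, some monomial of degree $n-2$ in $h$ and $H$
has positive degree on $D\cdot Z$. So these components contribute at most
$e_1+\cdots+e_{n-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}(b)]
Combine the three lemmas, with $\rho=L(f)-1$.
\end{proof}

\begin{example}\label{ex.brieskorn}
Let $f=x_1^{a_1}+\cdots+x_n^{a_n}$, where $2\le a_1<\cdots<a_n$ are pairwise
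coprime. Then $L(f)=a_n$. By Malgrange's theorem \cite{Malgrange75}, the roots
of $b_f/(s+1)$ are the numbers $-\sum_ik_i/a_i$ with $0<k_i<a_i$. These are
distinct, so $\deg b_f=1+\prod_i(a_i-1)$.

The integers $a_i=(m+i)\,n!+1$ are pairwise coprime. With this choice, the ratio
of the two sides of Theorem~\ref{thm.main}(b) tends to $1$ as $m\to\infty$.
\end{example}

\section{Proof of the results on Cayley identities}\label{sec.cayley}

\begin{proof}[Proof of Corollary~\ref{cor.homog}]
(a) The lower bound is Theorem~\ref{thm.main}(a). The upper bound is trivial for
$d=1$. For $d\ge2$ it follows from Lemmas~\ref{lem.length}--\ref{lem.bezout}
with $\rho=d-1$.

(b) Since $b_f$ divides $\beta$, we have
\[
 d\le L(f)\le N(f)\le\deg b_f\le\deg\beta\le d .
\]
All these numbers are therefore equal, and the divisibility in
\eqref{eq.divides} is an equality.
\end{proof}

For the converse, we begin with a computation that explains the coefficient
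$(n+d)/2$.

\begin{lemma}\label{lem.twoterms}
Let $f$ be nondegenerate of degree $d$. Let $g$ be a homogeneous polynomial of
degree $d$ such that $g(\nabla\log f)=1/f$. Then $f$ is homaloidal, and
\[
 g(\partial)f^{s+1}\;=\;\Bigl(s^d+\frac{n+d}{2}\,s^{d-1}+r(x,s)\Bigr)f^s ,
\]
where $r$ is homogeneous of degree $0$ in $x$ and has degree at most $d-2$
in $s$.
\end{lemma}

\begin{proof}
Put $\varphi=\log f$, $\psi=\log g$ and $p=\nabla\varphi(x)$, and let subscripts
denote derivatives. We have $\psi(p)=-\varphi(x)$, and $p\cdot x$ is constant by
Euler's identity. So the differential of $\psi(p)$ is $-p\cdot dx=x\cdot dp$.
Since $f$ is nondegenerate, it follows that $x=\nabla\psi(p)$. Thus $f$ is
homaloidal, and $(\psi_{ij}(p))$ is the inverse of $(\varphi_{ij}(x))$.

Euler's identity also gives $\sum x_ix_j\varphi_{ij}=-d$. Hence
\[
 \sum_{i,j}g_{ij}(p)\,\varphi_{ij}
 =g(p)\sum_{i,j}(\psi_{ij}+x_ix_j)\,\varphi_{ij}=\frac{n-d}{f}\,.
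\]
Now substitute this and $\sigma=s+1$ into the expansion
\[
 g(\partial)e^{\sigma\varphi}=e^{\sigma\varphi}\Bigl(\sigma^dg(p)
 +\tfrac12\sigma^{d-1}\sum_{i,j}g_{ij}(p)\varphi_{ij}+O(\sigma^{d-2})\Bigr).
 \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.converse}]
We start with (b). By Theorem~\ref{thm.main} and homogeneity, the inequality
$|f|^{d-1}\le C|\nabla f|^d$ holds on all of $\C^n$. This says that
$|g(p)|\le C|p|^d$ on a dense set of points $p$. So the rational function $g$
has no poles, and it is a polynomial.

In the rest of the proof, $R$ denotes the module generated by $f^s$ over the
Weyl algebra with $s$ adjoined. For $0\ne m=a(x,s)f^s\in R$, let $w(m)$ be the
total degree of the rational function $a$ in $(x,s)$. Let $\overline m$ be the
homogeneous part of $a$ of that degree. The operators $\partial_i$, $s$, $t$
multiply $\overline m$ by $\xi_i$, $s$, $f$, which have total degrees $0$, $1$,
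$d$.

The function $w$ is bounded below on $R$. To see this, note that $R$ is graded
by degree in $x$, so it suffices to consider homogeneous $m$. If
$\lt(m)=a_ps^p$, then $w(m)=\ord_0(a_p)+p$. This quantity is nonnegative on the
generators of $A$. By Proposition~\ref{prop.finite}, it is bounded below on the
homogeneous elements of $M$.

Since $f$ is homaloidal, $\C(x,s)=\C(\xi,s)$. The elements of this field that are
homogeneous of total degree $j$ form the line $\C(\xi)\,s^j$. Moreover
$\xi_1,\ldots,\xi_n,s$ are algebraically independent, so $R$ is torsion-free
over $\C[\partial,s]$. Let $K=\C(\partial_1,\ldots,\partial_n)$, and embed $R$
in
\[
 R_K\;:=\;K\otimes_{\C[\partial]}R .
\]
Extend $w$ and the bar to $R_K$ by $w(q^{-1}m)=w(m)$ and
$\overline{q^{-1}m}=\overline m/q(\xi)$.

Choose $0\ne e\in R_K$ with $w(e)$ minimal, say $w(e)=-\kappa'$. Since
$w(f^s)=0$, the integer $\kappa'$ is nonnegative. Given any nonzero $m\in R_K$,
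we can lower $w(m)$ by subtracting a suitable element of
$Ks^{w(m)+\kappa'}e$. As $w$ is bounded below, this process ends at $0$. Hence
$R_K=K[s]\,e$ is free of rank one. In particular,
\[
 f^s=h(s)\,e,\qquad te=\gamma(s)\,e ,
\]
where $h,\gamma\in K[s]$ and $\deg h=\kappa'$.

Because $f=s^d/g(\xi)$, the leading term of $\gamma$ is $s^d/g(\partial)$. On
the other hand, $b_f(s)e$ lies in $tR_K=K[s]\,\gamma(s)e$. So $\gamma$ divides
$b_f$ in $K[s]$. Both have degree $d$, and therefore $\gamma=b_f/g(\partial)$.
It follows that $g(\partial)f^{s+1}=h(s+1)\,b_f(s)\,e$, or equivalently
\begin{equation}\label{eq.h}
 h(s)\,g(\partial)f^{s+1}\;=\;h(s+1)\,b_f(s)\,f^s .
\end{equation}

Substitute Lemma~\ref{lem.twoterms} into \eqref{eq.h}. We find that the
polynomial
\[
 h(s+1)\,b_f(s)-h(s)\Bigl(s^d+\frac{n+d}{2}\,s^{d-1}\Bigr)\;\in\;K[s]
\]
sends $f^s$ to $h(s)\,(rf^s)$, on which $w\le\kappa'+d-2$. Its coefficient of
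$s^{\kappa'+d-1}$ must therefore vanish. This says that
$\kappa'+\sum_j\alpha_j=(n+d)/2$, so $\kappa=\kappa'$.

If $\kappa=0$, then $h\in K$. In that case \eqref{eq.h} is the required Cayley
identity. This proves (b), and also the ``if'' half of (a).

Conversely, suppose that \eqref{eq.cayleygen} holds. By
Corollary~\ref{cor.homog} we may normalize it so that $\beta=b_f$, which has
degree $d$. Comparing coefficients of $s^d$ gives $Q(\nabla\log f)=1/f$.
Lemma~\ref{lem.twoterms} then shows that $f$ is homaloidal and that
\eqref{eq.twoterms} holds.
\end{proof}

\noindent
{\bf Remark.} The polynomial $\gamma$ plays the part of the microlocal
$b$-function of Sato, Kashiwara, Kimura and Oshima \cite{SKKO} at the conormal
space of the origin. The new element is the integer $\kappa$, which measures by
how much $f^s$ fails to generate $R_K$ over $K[s]$.

\medskip
For degenerate $f$, equality in \eqref{eq.conj} does not imply a Cayley
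identity.

\begin{example}\label{ex.quintic}
Put $w_k=u^kv^{4-k}$ and $I=\{0,1,3,4\}$. Consider the quintic in six variables
\[
 f\;=\;\sum_{k\in I}y_kw_k .
\]
We claim that $\deg b_f=5$, and that $f$ satisfies no Cayley identity.

Let $\vartheta_u=u\partial_u$ and $\vartheta_v=v\partial_v$. Using rising
factorials, define the operators
\[
 X_k\;:=\;\partial_u^k\partial_v^{4-k}\,w_k
 \;=\;(\vartheta_u+1)_k\,(\vartheta_v+1)_{4-k}\qquad(0\le k\le4).
\]
Call an operator $X$ {\em admissible} if $(s+1)Xf^s\in\cD[s]f^{s+1}$. Since
$\partial_{y_k}f^{s+1}=(s+1)w_kf^s$, the operator $X_k$ is admissible for
$k\in I$.

For each $j\in I$ there are $a,b\in I$ with $w_2w_j=w_aw_b$. Then
\[
 (s+1)\,w_2\,y_j\partial_{y_j}f^s\;=\;y_j\partial_{y_a}\partial_{y_b}f^{s+1}.
\]
Since $\vartheta_uf^s=\sum_jj\,y_j\partial_{y_j}f^s$, the operator
$X_2\vartheta_u$ is admissible. So is $X_2(\vartheta_u+3)=(\vartheta_v+2)X_3$.
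Subtracting, we see that $X_2$ is admissible.

Vandermonde's convolution gives
$\sum_k\binom4kX_k=(\vartheta_u+\vartheta_v+2)_4$, which acts on $f^s$ as
$(4s+2)_4$. So $b_f$ divides $(s+1)(4s+2)_4$, and $\deg b_f=5$ by
Corollary~\ref{cor.homog}.

Suppose now that \eqref{eq.cayleygen} holds. Using the torus that rescales the
variables and preserves the line $\C f$, we may assume that
$Q=\sum_{k\in I}c_k\,\partial_{y_k}\partial_u^k\partial_v^{4-k}$. Apply the
identity for all integers $s\ge0$. It shows that $\sum_{k\in I}c_kX_k$ is a
polynomial in $\vartheta_u+\vartheta_v$. Its quartic part has no term
$\vartheta_u^2\vartheta_v^2$, so that part vanishes. Hence all $c_k=0$, a
contradiction.

By homogeneity, it follows that no operator $P$ of total order at most $5$
satisfies \eqref{eq.BS} with $b\ne0$.
\end{example}

\section{Proof of the applications}\label{sec.apps}

\begin{proof}[Proof of Corollary~\ref{cor.bounded}]
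(a)$\Rightarrow$(b). By Theorem~\ref{thm.main}(b), the degrees of the $b_f$ are
bounded. Suppose that a root of $b_f$ has denominator $q$. By
\eqref{eq.divides}, the $q$-th cyclotomic polynomial divides the minimal
polynomial of $T$. Its degree is then at most $\deg b_f$, so $q$ is bounded.

(b)$\Rightarrow$(c). The roots of $b_f$ lie in $[-n,0)$ and have multiplicity at
most $n$ \cite{Saito94}.

(c)$\Rightarrow$(a). This follows from Theorem~\ref{thm.main}(a).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.null}]
(a) Here every component of the divisor of $\fj$ on $\widetilde Y$ lies over the
origin. By Lemma~\ref{lem.orders} and Theorem~\ref{thm.main}(a), the ideal
$\fm^{N-1}$ lies in the integral closure of $\fj$. That is also the integral
closure of the Jacobian ideal, since $|f|\le C|\nabla f|$. This gives the stated
inequality.

The Milnor number is the multiplicity of the Jacobian ideal, so it is at most
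$(N-1)^n$. The last assertion is the Kuiper--Kuo criterion: the inequality
$|\nabla f|\ge c|x|^{N-1}$ implies that the $N$-jet of $f$ determines its
topological type (see \cite{Teissier} for the complex case).

(b) Musta\c t\u a \cite{Mustata} proved that the Bernstein--Sato polynomial of
$\sum_iy_iF_i(x)$ is $s+1$ times that of $\fa$. So it has degree $N+1$. Apply
Theorem~\ref{thm.main} to this function near $(x_0,0)$, where $x_0\in V(\fa)$.
At the point $y=\lambda\overline{F(x)}/|F(x)|$, with $\lambda>0$ small, we get
\[
 (\lambda|F|)^{N/(N+1)}\;\le\;C\bigl(|F|+\lambda\,\bigl|\nabla|F|\bigr|\bigr).
\]
Here $\nabla$ is the real gradient in $x$.

Choose $\lambda=(2C)^{1+1/N}|F|^{1/N}$, so that the left side equals $2C|F|$.
Then $|F|\le\lambda\,|\nabla|F||$. In other words, the gradient of $|F|^{1/N}$
has length at least some $c>0$ near $x_0$, off $V(\fa)$. The path of steepest
descent from $x$ therefore reaches $V(\fa)$ within length $|F(x)|^{1/N}/c$.
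This proves the inequality.

Consequently every element of $(\sqrt\fa)^N$ is locally $O(|F|)$, and so is
integral over $\fa$ \cite{LJT}. The last inclusion follows from the
Brian\c con--Skoda theorem \cite{BS}, which says that the integral closure of
$\fa^n$ lies in $\fa$.
\end{proof}

\section{Further generalizations?}\label{sec.further}

Theorem~\ref{thm.converse} is a criterion, not a list of polynomials, and we do
not know whether all of its conditions are needed. We know no example with
$\kappa>0$.

\begin{question}
Is the module $M$ of leading terms always contained in $\overline A$?
\end{question}

A positive answer would give $w\ge0$ on $R$, and hence $\kappa'=0$, in the proof
of Theorem~\ref{thm.converse}. Every homaloidal polynomial whose multiplicative
Legendre transform is a polynomial would then satisfy a Cayley identity. This is
the class of polynomials singled out by Etingof, Kazhdan and Polishchuk
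\cite{EKP}. We have proved only that $M\subseteq f^{-c}\overline A$ for some
$c$.

\begin{question}
If $f$ is nondegenerate and $\deg b_f=\deg f$, must $f$ be homaloidal?
\end{question}

Finally, Corollary~\ref{cor.null}(a) reduces isolated singularities with a given
$b_f$ to polynomials of bounded degree. For non-isolated singularities,
\eqref{eq.bezout} bounds the Segre numbers, but we have no analogous reduction.

\begin{question}
For fixed $n$, do only finitely many topological types of germs have a given
Bernstein--Sato polynomial?
\end{question}

\appendix
\section{An arithmetic proof for polynomials}

We give here a short proof of \eqref{eq.conj} that uses nothing about $b_f$
except that its roots are negative rational numbers. The idea of studying
\eqref{eq.BS} at a prime $p$ comes from Musta\c t\u a, Takagi and Watanabe
\cite{MTW}. We keep track of the full $p$-adic valuation.

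\begin{proposition}
Let $f\ne0$ be a polynomial over a field of characteristic zero, vanishing to
order $d$ at the origin. Then $N:=\deg b_f\ge d$.
\end{proposition}

\begin{proof}
Write $P(s)f^{s+1}=b_f(s)f^s$, where $P$ has polynomial coefficients. Iterating,
we obtain for each integer $k\ge1$
\begin{equation}\label{eq.iterate}
 P(0)P(1)\cdots P(k-1)\,f^k\;=\;b_f(0)\,b_f(1)\cdots b_f(k-1).
\end{equation}
The coefficients of $f$ and $P$ generate a finitely generated $\Q$-algebra. We
may specialize them to algebraic numbers; this preserves \eqref{eq.iterate}, and
$f$ still vanishes to order at least $d$. Choose a prime $p$, and a valuation
$v$ with $v(p)=1$, for which these coefficients and all the $\alpha_j$ are
integral.

Write the operator in \eqref{eq.iterate} as
$\sum c_{\lambda\mu}\,x^\lambda\partial^\mu$, so that $v(c_{\lambda\mu})\ge0$.
Evaluate \eqref{eq.iterate} at $x=0$. The left side becomes
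\[
 \sum_\mu c_{0\mu}\,\mu_1!\cdots\mu_n!\;[x^\mu]f^k ,
\]
and only the terms with $|\mu|\ge dk$ contribute. For these, Legendre's formula
gives
\[
 v(\mu_1!\cdots\mu_n!)\;\ge\;\sum_{1\le i\le\log_pk}\Bigl(\frac{dk}{p^i}-n\Bigr)
 \;=\;\frac{dk}{p-1}-O(\log k).
\]

On the right side, each $\alpha_j$ is a positive rational number. At most
$k/p^i+1$ of the numbers $\alpha_j,\alpha_j+1,\ldots,\alpha_j+k-1$ are divisible
by $p^i$, and none is divisible once $p^i$ exceeds a constant multiple of $k$.
So the right side has valuation at most $Nk/(p-1)+O(\log k)$. Letting
$k\to\infty$ gives $N\ge d$.
\end{proof}

\end{document}
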